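# Kähler–Einstein metrics on all smooth hypersurfaces of large dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth hypersurface of degree $d\ge 3$ and dimension $n\ge 2d(d-1)$ is K-stable, and so admits a Kähler–Einstein metric. We also settle all remaining dimensions in degrees five and six.

## 1. Introduction

Chen, Donaldson and Sun [CDS] proved that a K-polystable Fano manifold admits a Kähler–Einstein metric (see also [T]). To know which Fano manifolds have such metrics, one must still verify this condition. The basic test case is the conjecture that every smooth hypersurface $X\subset\mathbf P^{n+1}$ of degree $3\le d\le n+1$ is K-stable [XZ, Problem 6].

A *general* such hypersurface is K-stable, because the Fermat hypersurface is and K-stability is open [Z, BLX]. For *every* smooth hypersurface, the following cases were known, where $r=n+2-d$.

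- $r=1$, by Fujita [F]; $r=2$ or $n\ge r^3$, by Abban and Zhuang [AZ1, AZ2].
- $d=3$, by Tian, Y. Liu–C. Xu and Y. Liu for $n\le4$. All dimensions are covered by 2026 manuscripts of Kong–Shen–Zhao–Zhao and Pan–Wu; see the account in [LX].
- $d=4$; or $n\le 2d$; or $(d,n)=(5,11)$, by a recent preprint of K. Liu and H. Xu [LX].

For each $d\ge5$, these results cover only finitely many dimensions. We cover all but finitely many.

**Theorem.** *Let $X\subset\mathbf P^{n+1}_{\mathbf C}$ be a smooth hypersurface of degree $d\ge3$. Suppose that either*

1. *$n\ge 2d(d-1)$, or*
2. *$d\in\{5,6\}$ and $n>2d$.*

*Then $X$ is K-stable and admits a Kähler–Einstein metric.*

Combining this with the range $n\le2d$ of [LX] gives:

**Corollary.** *Every smooth Fano hypersurface of degree five or six admits a Kähler–Einstein metric.*

The Theorem itself does not depend on the 2026 preprints. We do not prove the full conjecture: the range $d\ge7$, $2d<n<2d(d-1)$ is not treated here.

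**Method.** As in [SS, L, LX], we view $X$ as a limit of K-stable hypersurfaces and compare it with the K-polystable limit $X_0$ of the same family. We do not classify $X_0$. Instead we extend the degeneration to one of the ambient space, chosen minimally. Two numbers are attached to the ambient degeneration: a Futaki-type invariant $\beta$, and a measure $\eta\ge0$ of its nonlinearity.

Minimality and the smoothness of $X$ force $\beta<(1-1/d)\eta$ unless $\eta=0$, provided $n\ge 3d-4$ (§4). Interpolation at three points gives $\beta\ge\frac56\eta$, and interpolation at four suitable coplanar points gives $\beta\ge\eta$ (§3). In large dimension such four points exist (§5). Hence $\eta=0$, and then $X\cong X_0$.

Lemma 2.1 follows the comparison of fillings in [BX]. The use of slope inequalities for jets of the limiting hyperplane system appears in [LX]. Refinement by a subvariety, and estimates at several points, are ideas of [AZ1].

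## 2. The K-polystable limit

Put
$$m=n+2,\qquad a=d-1,\qquad r=m-d,\qquad \kappa=\frac{n+1}{r}=1+\frac ar .$$
Let $O=\mathbf C[[\tau]]$ and $K=\mathbf C((\tau))$. For lattices $M,M'$ in a $K$-vector space, $[M:M']$ denotes the signed index. It is the length of $M/M'$ when $M'\subset M$. A bar denotes reduction modulo $\tau$.

Join $X$ to the Fermat hypersurface by a pencil. By properness of K-moduli [LXZ, Xu], after a finite base change and completion we obtain:

- a form $f\in O[x_1,\dots,x_m]$ of degree $d$ whose reduction defines $X$;
- a $\mathbf Q$-Gorenstein family $\mathcal X'$ over $O$ with generic fibre $\{f=0\}$ and K-polystable klt Fano special fibre $X_0$.

Write $P=K[x]$ and $R=P/(f)$. A *model* of $P$ or $R$ is a finitely generated graded $O$-subalgebra which is a lattice in each degree and whose reduction is a normal domain. The standard models are $O[x]$ and $\mathcal R^0=O[x]/(f)$.

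The hyperplane class extends to a Weil divisor $\mathcal L$ on $\mathcal X'$ with $r\mathcal L\sim-K_{\mathcal X'}$. Let $L=\mathcal L|_{X_0}$. The sheaves $\mathcal O(k\mathcal L)$ are Cohen–Macaulay [KM, 5.25], so they restrict to $\mathcal O_{X_0}(kL)$. By Kawamata–Viehweg vanishing,
$$\mathcal R=\bigoplus_{k\ge0} H^0(\mathcal X',k\mathcal L)$$
has reduction $\bigoplus_k H^0(X_0,kL)$. It is therefore a model of $R$. Let $W=\operatorname{Spec}\overline{\mathcal R}$ be the cone over $X_0$.

For a model $\mathcal P$ of $P$, set
$$S(\mathcal P)=\lim_{k\to\infty}\frac{[\mathcal P_k:O[x]_k]}{k\dim P_k}.$$
The limit exists by the theory of relative volumes of graded norms [CM]. Let $A(\mathcal P)$ be the order of $dx=dx_1\wedge\dots\wedge dx_m$ along the special fibre, as a relative canonical form. Define $S(\mathcal R)$ and $A(\mathcal R)$ in the same way, using $\mathcal R^0$ and $\Omega=\operatorname{Res}(dx/f)$.

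**Lemma 2.1.** $A(\mathcal R)\le rS(\mathcal R)$.

*Proof.* Take $k$ sufficiently divisible. Choose a basis $g_i$ of $\mathcal R^0_k$ such that the $\tau^{-e_i}g_i$ form a basis of $\mathcal R_k$. Let $D_k$ be the sum of the divisors of these sections on $\mathcal X'$, divided by $k\dim R_k$. It restricts to a basis type divisor on $X_0$. By K-semistability [BJ] and inversion of adjunction, $(\mathcal X',X_0+c_kD_k)$ is log canonical for some $c_k\to r$.

Let $u$ be the valuation of the original special fibre $X$, and let $kb=\min u(\mathcal R_k)$. The number $b$ is independent of sufficiently divisible $k$. Then $u(D_k)\to-S(\mathcal R)-b$. Since $\tau^{-A(\mathcal R)}\Omega$ trivializes $K_{\mathcal X'}+r\mathcal L$, the log discrepancy of $u$ for $(\mathcal X',X_0)$ is $-A(\mathcal R)-rb$. Hence $-A(\mathcal R)-rb\ge r(-S(\mathcal R)-b)$. ∎

**Lemma 2.2.**

1. *$W$ has no nonzero homogeneous vector field of degree $\le-1$.*
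2. *If $1\le b<r/a$, then $W_{\rm reg}$ has no nonzero homogeneous $b$-form of degree $b-1$.*
3. *If $b$ linearly independent elements of $\overline{\mathcal R}_1$ generate a field of transcendence degree $b-h$, then $h\le ba/r$.*

*Proof.* Outside codimension two, $W$ is a $\mathbf G_m$-bundle over the smooth locus of $X_0$. Its invariant one-forms give the canonical extension
$$0\to\Omega^1_{X_0}\to\mathcal E\to\mathcal O\to0,$$
and $\mathcal E\otimes L$ is the first jet bundle of $L$.

The variety $X_0$ has a weak Kähler–Einstein metric [LXZ]. Druel, Guenancia and Păun [DGP] proved that the canonical extension on such a variety is slope semistable for the anticanonical polarization. So are its dual and its symmetric and exterior powers. Normalize $\deg L=1$, so that $\mathcal E$ has slope $-1/\kappa$.

A vector field of degree $-k$ embeds $L^k$ in $\mathcal E^\vee$, so $k\le1/\kappa<1$. This proves (1). A form as in (2) gives $b-1\ge b/\kappa$, that is, $b\ge(n+1)/a>r/a$.

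For (3), the image of $\mathcal O^b\to\mathcal E\otimes L$ has rank $b-h$. Filter the kernel by order of vanishing. Its graded pieces embed in $\operatorname{Sym}^j\Omega^1\otimes L\subset\operatorname{Sym}^j\mathcal E\otimes L$ with $j\ge2$. Taking degrees gives
$$0\le(b-h)(1-1/\kappa)+h(1-2/\kappa),$$
which says $h\le b(\kappa-1)$. ∎

## 3. A quantitative form of the stability of projective space

In this section $\mathcal P$ is any model of $P$. Put $Y=\operatorname{Spec}\overline{\mathcal P}$ and
$$\beta=A(\mathcal P)-mS(\mathcal P).$$

After a coordinate change in $GL_m(O)$, the lattice $\mathcal P_1$ has a basis $\ell_i=\tau^{-\lambda_i}x_i$. Let $\lambda=\sum\lambda_i$ and $\partial_i=\partial/\partial\ell_i$. We use the $\ell_i$ as coordinates on $K^m$.

At the generic point of $Y$, the Jacobian of $\ell:\operatorname{Spec}\mathcal P\to\mathbf A^m_O$ has elementary divisors $\tau^{\rho_i}$, with $\rho_1\ge\dots\ge\rho_m\ge0$. Set
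$$\eta=\tfrac12(\rho_1+\rho_2),\qquad \nu=\sum\rho_i.$$
Then $A(\mathcal P)=\lambda+\nu$ and $\nu\ge2\eta$. Moreover,
$$\tau^{\rho_1}\partial_i\ \text{ and }\ \tau^{2\eta}\partial_i\wedge\partial_j\ \text{ are regular where $\operatorname{Spec}\mathcal P$ is smooth over }O.\tag{3.1}$$

Let $Z\subset\mathbf C^m$ be the closure of $\ell(Y)$. It is an irreducible cone that spans $\mathbf C^m$. Its codimension $s$ is the number of positive $\rho_i$.

If $\eta=0$, the $\bar\ell_i$ are algebraically independent. Comparing Hilbert functions then gives $\mathcal P=O[\ell]$ and $\beta=0$. Assume for the rest of this section that $\eta>0$.

By a *point* we mean an $O$-point $p$ of $\operatorname{Spec}\mathcal P$ whose reduction $\bar p$ is a smooth point of $Y$. We identify $p$ with $\ell(p)\in O^m$. Its tangent lattice $\Lambda_p\subset O^m$ has index $\nu$. It contains $p$, because the Euler field $\mathrm{Eu}$ is regular.

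Let $\Pi\subset O^m$ be a direct summand with basis $p,p',p''$. By (3.1), the trivector field
$$\tau^{2\eta}\,\mathrm{Eu}\wedge\partial_{p'}\wedge\partial_{p''}\tag{3.2}$$
is regular near $\bar p$, where $\partial_{p'}$ denotes the constant field with value $p'$. Hence $[\Pi:\Pi\cap\Lambda_p]\le2\eta$.

Call $\Pi$ *transverse at $p$* if equality holds. Equivalently, (3.2) is nonzero at $\bar p$. This is an open condition on the reductions of $p,p',p''$.

For general $\bar p$, there is a basis $e_i$ of $O^m$ with $\Lambda_p=\bigoplus\tau^{\rho_i}Oe_i$. Let $\omega_i$ be the reductions of the dual basis. Then $\omega_1,\dots,\omega_s$ span the conormal space of $Z$ at $\ell(\bar p)$, and we have the following sufficient condition.

> **(T)** If $\omega_1,\omega_2$ are independent on $\overline\Pi$, then $\Pi$ is transverse at $p$. When $s=1$, it suffices that $\omega_1|_{\overline\Pi}\ne0$.

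**Proposition 3.1.**

1. *One has $\beta\ge\frac56\eta$, and also $\beta\ge\frac{119}{144}\eta+\frac1{48}(\rho_1-\rho_2)$.*
2. *Suppose a rank three summand $\Pi$ contains four points, any three of which form a basis, and is transverse at each of them. Then $\beta\ge\eta$.*

*Proof.* **Local estimate.** Let $\Pi$ be transverse at $p$. Choose $O$-linear coordinates $z_1,z_2,z_3,y_1,\dots,y_{m-3}$ with $\Pi=\{y=0\}$ and $p=(1,0,\dots,0)$. Put
$$\Lambda'=(\Lambda_p\cap\Pi)/Op,\qquad\Lambda''=\Lambda_p/(\Lambda_p\cap\Pi).$$
These have index $2\eta$ in $\Pi/Op$ and index $\nu-2\eta$ in $O^m/\Pi$, respectively. Let $\gamma$ be the least integer with $\tau^\gamma\partial_{z_2}\in\Lambda'$.

The field (3.2) defines an involutive subbundle of the relative tangent bundle near $\bar p$. Over $K$, its leaf through $p$ is $\Pi_K$. Since $O$ is a $\mathbf Q$-algebra, the formal Frobenius theorem gives coordinates over $O$, centred at $p$, in which this leaf is a coordinate subspace. Elements of $\mathcal P$ have integral expansions in these coordinates.

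Suppose $g\in\mathcal P_k$ vanishes to order at least $j$ along $\Pi_K$, and its part of degree $j$ in $y$ vanishes to order at least $e$ at $p$. The corresponding leading term is a tensor, so it lies in
$$\operatorname{Sym}^j(\Lambda''^\vee)\otimes\operatorname{Sym}^e(\Lambda'^\vee).$$
If $z_2$ occurs in this term with exponent at most $b$, the coefficient of $z_2^bz_3^{e-b}$ therefore lies in
$$\tau^{-\gamma b-(2\eta-\gamma)(e-b)}\operatorname{Sym}^j(\Lambda''^\vee).\tag{3.3}$$
Call $\gamma b+(2\eta-\gamma)(e-b)$ the *cost* of this coefficient.

**Summation.** Suppose that, for each $N$, the module $O[z]_N$ has a filtration by direct summands with rank one quotients. Suppose each quotient is identified with $O$ by a leading coefficient as above, at some transverse point of $\Pi$. Let the average cost be $(\sigma+o(1))N$.

Filter $P_k$ by the order $j$ along $\Pi_K$, and refine using these filtrations with $N=k-j$. Indices add over graded pieces. By (3.3), each basis element contributes to $[\mathcal P_k:O[\ell]_k]$ at most its cost plus $j(\nu-2\eta)/(m-3)$. The average of $j$ is $k(m-3)/m$, and the average of $N$ is $3k/m$. Thus $mS(\mathcal P)\le\lambda+\nu-2\eta+3\sigma$, that is,
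$$\beta\ge2\eta-3\sigma.\tag{3.4}$$

**Four points.** Impose multiplicities $(i+1,i,i,i)$ if $N=2i$, and $(i,i,i,i-1)$ if $N=2i-1$. In each case the number of conditions is $\binom{N+2}2$, and the multiplicities sum to $2N+1$. A form over $\mathbf C$ satisfying these conditions vanishes on every smooth conic through the four reduced points, so it is zero.

These jets therefore give coordinates on $O[z]_N$. Impose them in order of increasing $e$, and for fixed $e$ and a fixed point in order of decreasing $b$. The coefficients of order $e$ have average cost $\eta e$, and the average of $e$ is $N/3+O(1)$. So $\sigma=\eta/3$, and (3.4) proves (2).

**Three points.** Take three points with general reductions. Since $Z$ spans $\mathbf C^m$, (T) shows that their span is transverse at each. Use them as the coordinate points $p_1,p_2,p_3$. By generality, $\gamma=\rho_1$ for each coordinate direction at each point.

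Fix $0\le\theta\le1/12$. Write monomials of degree $N$ as $z^{N\alpha}$, with $\alpha$ in the standard triangle. Assign a monomial to $p_i$ if the $i$-th entry of $(\alpha_1,\alpha_2,\alpha_3-\theta)$ is the first largest entry. Order the monomials by decreasing value of this maximum, and then by $i$. Break the remaining ties by decreasing $\alpha_2$ when $i=1$, and by decreasing $\alpha_1$ otherwise.

This gives a filtration of the required kind. The costs at $p_1,p_2,p_3$, divided by $N$, are
$$\rho_1\alpha_2+\rho_2\alpha_3,\qquad\rho_1\alpha_1+\rho_2\alpha_3,\qquad\rho_1\alpha_1+\rho_2\alpha_2 .$$
The average of $\max\alpha_i$ over the triangle is $11/18$. For $\theta=0$, symmetry therefore gives $\sigma=7\eta/18$. By (3.4), $\beta\ge5\eta/6$.

For $\theta>0$, the monomials that are reassigned are those with $0<v<\theta$, where $v=\alpha_3-\max(\alpha_1,\alpha_2)$. After averaging over $\alpha_1\leftrightarrow\alpha_2$, their normalized cost changes by
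$$\eta v-\tfrac12(\rho_1-\rho_2)\big(\alpha_3-\min(\alpha_1,\alpha_2)\big).$$
On $(0,1)$ the variable $v$ has density $\frac23(1-v)$. Given $v$, the last bracket has mean $(1+3v)/4$. Since $(1-v)(1+3v)\ge1$ on $[0,\theta]$, the change in $3\sigma$ is at most $\eta\theta^2-(\rho_1-\rho_2)\theta/4$. Taking $\theta=1/12$ completes the proof of (1). ∎

In particular, $\beta\ge0$ for every model of $P$. The second inequality in (1) is needed only for $(d,n)=(6,13)$.

## 4. The minimal ambient model

A model $\mathcal P$ of $P$ *extends $\mathcal R$ at level $t$* if $F=\tau^{-t}f$ lies in $\mathcal P$ and restriction induces $\mathcal P/F\mathcal P\cong\mathcal R$. In that case
$$A(\mathcal P)=A(\mathcal R)+t,\qquad mS(\mathcal P)=(m-1)S(\mathcal R)+t/d.\tag{4.1}$$
The first identity is adjunction. The second follows by comparing leading terms in
$$[\mathcal P_k:O[x]_k]=[\mathcal P_{k-d}:O[x]_{k-d}]+t\dim P_{k-d}+[\mathcal R_k:\mathcal R^0_k].$$

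**Proposition 4.1.** *After a finite base change, $\mathcal R$ has an extension $\mathcal P$ such that $\overline{\mathcal P}$ has no nonzero homogeneous derivation of degree $-d$.*

*Proof.* Fix homogeneous generators of $\mathcal R$ over $O$, and finitely many homogeneous defining relations $Q_l$. Lift the generators to homogeneous $g_i\in P$. Since $P=K[g,f]$, we can write
$$Q_l(g)=\sum_{j\ge1}f^jQ_{lj}(g),\tag{4.2}$$
where the $Q_{lj}$ are homogeneous polynomials over $K$. The exponents $j$ are bounded independently of all choices of lifts.

Call $t\in\mathbf Q$ *admissible* if the lifts and (4.2) can be chosen so that every $\tau^{jt}Q_{lj}$ has integral coefficients. Large $t$ are admissible.

For admissible $t$, let $O'=\mathbf C[[\tau^{1/N}]]$ with $Nt\in\mathbf Z$, and put $\mathcal P=O'[g,F]$. By (4.2), $\mathcal P/F\mathcal P=\mathcal R\otimes O'$. Thus $\bar F$ is a nonzerodivisor of positive degree in $\overline{\mathcal P}$, with quotient the normal domain $\overline{\mathcal R}$. It follows that $\overline{\mathcal P}$ is a normal domain, so $\mathcal P$ is an extension over $O'$.

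By (4.1) and $\beta\ge0$, admissible levels are bounded below. For each choice in (4.2), the least admissible level has bounded denominator. Hence there is a least admissible $t$. Let $\mathcal P$ be an extension obtained at this level.

Suppose $\vartheta\ne0$ is a derivation of $\overline{\mathcal P}$ of degree $-d$. Then $\vartheta(\bar F)$ is a constant. If this constant is zero, divide $\vartheta$ by the highest possible power of $\bar F$ and restrict to $W$. This contradicts Lemma 2.2(1).

We may therefore assume $\vartheta(\bar F)=1$. The Galois group of $O'/O$ acts on $\overline{\mathcal P}$, with $\bar F$ as an eigenvector. Projecting $\vartheta$ to the appropriate eigenspace, we may also assume that $\ker\vartheta$ is Galois stable. Having negative degree, $\vartheta$ is locally nilpotent. So $\overline{\mathcal P}=(\ker\vartheta)[\bar F]$.

Choose new lifts $g'_i\in\mathcal P$ of the same generators, with $\bar g_i'\in\ker\vartheta$. By Galois averaging, take $g_i'\in P$. We still have $\mathcal P=O'[g',F]$. Each $Q_l(g')$ lies in $F\mathcal P$, and its reduction lies in $\ker\vartheta\cap(\bar F)=0$. Thus $Q_l(g')\in\tau^{1/N}F\mathcal P$.

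Expand this element in $g'$ and $F$, and average the coefficients of the powers of $f$. We obtain (4.2) over $K$, with every coefficient of $Q_{lj}$ of order strictly greater than $-jt$. This contradicts the minimality of $t$. ∎

Replace $O$ by $O'$ and fix this extension. Write $S=S(\mathcal P)$, and use the notation of §3. By (4.1), Lemma 2.1 is equivalent to
$$\frac{d(m-1)}{a}\,\beta\le m(t-dS).\tag{4.3}$$

We now bound the right side. Put $h_i=\partial_iF$. The next lemma finds a valuation of controlled discrepancy at which all the $h_i$ are small.

**Lemma 4.2.** *There are a homogeneous prime divisor $B\subset Y$, a valuation $u$ that is nonnegative on $\mathcal P$ with $u(\tau)=1$, and a number $\varepsilon\ge0$ with the following properties. If $q=\min_iu(h_i)$, then*
$$\varepsilon\le2q+2\eta,\qquad\varepsilon\le q+\rho_1.\tag{4.4}$$
*For every $g\in\mathcal P$ with $\bar g\ne0$,*
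$$u(g)\le\varepsilon\operatorname{ord}_B(\bar g).\tag{4.5}$$

*Proof.* Let $q_0=\min\operatorname{ord}_Y(h_i)$, attained say at $i=1$. By (3.1), $q_0\ge-\rho_1$.

Consider the rational vector fields $\xi_i=\partial_i/h_i$, which have degree $-d$. Since $\xi_1(F)=1$, there is $c\ge0$ such that $\tau^c\xi_1$ reduces to a nonzero rational vector field $\vartheta$ on $Y$. By Proposition 4.1 and normality, $\vartheta$ has a pole along a homogeneous prime divisor $B$.

Let $\mathcal O_B$ be the local ring of $\operatorname{Spec}\mathcal P$ at the generic point of $B$. It is regular of dimension two, with $\tau$ a regular parameter. Its relative tangent module $\Theta$ is free.

The ideal $J=(\tau^{-q_0}h_i)\subset\mathcal O_B$ is the unit ideal away from the closed point. Indeed, over $K$ the $h_i$ vanish simultaneously only at the origin, which has codimension $m>2$. Blow up base points successively, to obtain $\Sigma\to\operatorname{Spec}\mathcal O_B$ on which $J$ is invertible.

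For each component $E$ of $\{\tau=0\}\subset\Sigma$, including the strict transform $E_0$, let $a_E$ be its log discrepancy for the pair $(\operatorname{Spec}\mathcal O_B,\operatorname{div}\tau)$. Set
$$u_E=\frac{\operatorname{ord}_E}{\operatorname{ord}_E\tau},\qquad\varepsilon_E=\frac{a_E}{\operatorname{ord}_E\tau},\qquad q_E=\min_iu_E(h_i).$$
Inversion of adjunction gives (4.5) for each $E$.

We also have $a_E\le\operatorname{ord}_EJ$, by induction. Both sides vanish for $E_0$. When a base point is blown up, the new log discrepancy is at most one plus the sum of those of the components through the point. The new order of $J$ is at least one plus the corresponding sum of orders. Hence $\varepsilon_E\le q_E-q_0\le q_E+\rho_1$.

Suppose that $\varepsilon_E>2q_E+2\eta$ for every $E$. Cover $\Sigma$ by the open sets $U_i$ on which $\tau^{-q_0}h_i$ generates $J$. On $U_i\cap U_j$,
$$\xi_i-\xi_j=\pm\frac{\iota_{dF}(\partial_i\wedge\partial_j)}{h_ih_j}.$$
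By (3.1), the numerator lies in $\tau^{-2\eta}\Theta$. So $\xi_i-\xi_j$ has order strictly greater than $-a_E$ along each $E$. These differences therefore form a cocycle with values in
$$\Theta\otimes\mathcal O_\Sigma\Big(\sum(a_E-1)E\Big)\cong\Theta\otimes\omega_\Sigma .$$

Since $H^1(\Sigma,\omega_\Sigma)=0$, we have $\xi_i-\xi_j=\zeta_i-\zeta_j$ for sections $\zeta_i$ of this sheaf. The $\zeta_i$ vanish along $E_0$, because $a_{E_0}=0$. The fields $\xi_i-\zeta_i$ glue to an element $\xi\in\Theta[1/\tau]$.

Now $\tau^c\xi$ is regular at the generic point of $E_0$, so it lies in $\Theta$. Its reduction is $\vartheta$. Thus $\vartheta$ is regular along $B$, a contradiction. Some $E$ therefore satisfies both inequalities in (4.4). ∎

**Proposition 4.3.** *If $a\kappa\le m$, then*
$$\frac{dn+1}{a}\,\beta\le n\eta+\max\Big(0,\ a\kappa-\frac m2\Big)(\rho_1-\rho_2).$$

*Proof.* Take $B,u,\varepsilon,q$ from Lemma 4.2. We first show that every basis of $\overline{\mathcal P}_k$ has average order along $B$ at most $(\kappa/m+o(1))k$.

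The maximal average is attained by any basis compatible with $\operatorname{ord}_B$. Choose one that is also compatible with the $\bar F$-adic filtration. Its elements have the form $\bar F^jg$, where for fixed $j$ the restrictions $g|_W$ form a basis of $\overline{\mathcal R}_{k-jd}$. The average of $j$ is $(1/(md)+o(1))k$, which settles the case $B=W$.

If $B\neq W$, let $B'$ be a component of $B\cap W$. It is the cone over a prime divisor of $X_0$. Both $W$ and $Y$ are smooth at its generic point, so $\operatorname{ord}_Bg\le\operatorname{ord}_{B'}(g|_W)$. By K-semistability of $X_0$ [BJ], a basis of $\overline{\mathcal R}_N$ has average order at most $(1/r+o(1))N$ along $B'$. The average of $k-jd$ is $((m-1)/m+o(1))k$. This proves the claim.

Choose an $O$-basis of $\mathcal P_k$ that is orthogonal for the norm $u$. Applying (4.5) to it and comparing determinants, we find that every $O$-basis of $O[x]_k$ has average $u$-value at most
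$$\big(S+\varepsilon\kappa/m+o(1)\big)k.$$

Because $X$ is smooth, $O[x]$ is a finite free graded module over $O[f_1,\dots,f_m]$, where $f_i=\partial f/\partial x_i=\tau^{t-\lambda_i}h_i$. So $O[x]_k$ has a basis of monomials in the $f_i$ times members of a fixed finite set. Each $f_i$ has average exponent $(1/(am)+o(1))k$ in this basis. Therefore
$$mq+mt-\lambda\le amS+a\kappa\varepsilon .$$
Since $\lambda-mS=\beta-\nu\le\beta-2\eta$, we obtain
$$m(t-dS)\le\beta-2\eta+(a\kappa\varepsilon-mq).$$

If $a\kappa\le m/2$, the last bracket is at most $m\eta$ by (4.4). If $m/2\le a\kappa\le m$, it equals
$$(m-a\kappa)(\varepsilon-2q)+(2a\kappa-m)(\varepsilon-q),$$
which is at most $m\eta+(a\kappa-m/2)(\rho_1-\rho_2)$, again by (4.4). Now combine with (4.3), using $d(m-1)-a=dn+1$. ∎

## 5. Four coplanar points

**Proposition 5.1.** *If $n\ge2d(d-1)$ and $\eta>0$, then $\mathcal P$ satisfies the hypothesis of Proposition 3.1(2).*

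*Proof.* The assumption says that $2a+1<r/a$. Restriction identifies $\overline{\mathcal P}_1$ with $\overline{\mathcal R}_1$, and $\ell(W)\subset Z$. Lemma 2.2(3) gives $s\le ma/r=a+ad/r<a+1$. Hence
$$1\le s\le a,\qquad 2s+1<r/a .$$
Applying Lemma 2.2(3) again gives the following.

> **(I)** Any $b\le2s+1$ linearly independent linear forms are algebraically independent on $W$, and hence on $Y$.

For a general point $\bar p_i\in Y$, let $T_i$ and $N_i$ be the tangent and conormal spaces of $Z$ at $\ell(\bar p_i)$. By (I) applied to $N_1$, a general pair satisfies $N_1\cap N_2=0$. So the map
$$(\bar p_1,\bar p_2)\longmapsto\ell(\bar p_1)+\ell(\bar p_2)$$
is smooth on a symmetric dense open set $G\subset Y_{\rm reg}\times Y_{\rm reg}$.

Let $\Gamma$ be the connected component of $G\times_{\mathbf C^m}G$ containing the diagonal. It is smooth and irreducible. By Hensel's lemma, each element of $\Gamma$ lifts to four points satisfying
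$$p_1+p_2=p_3+p_4 .$$
For fixed $\bar p_1,\bar p_2$, the vector $\ell(\bar p_3)$ moves in a family of dimension $m-2s>2$. At a general element of $\Gamma$, the points $p_1,p_2,p_3$ therefore span a rank three summand $\Pi$. Any three of the four points form a basis of it.

The permutations $(12)(34)$ and $(13)(24)$ preserve $\Gamma$. Since transversality is open, it suffices to prove transversality at $p_1$ somewhere on $\Gamma$. If $s=1$, this follows from (T), because $\omega_1(\bar p_2)\ne0$ for general $\bar p_2$. Suppose that $s\ge2$ and that transversality always fails.

Fix a general $\bar p_1$, and let $\Phi=\langle\omega_1,\omega_2\rangle\subset N_1$ be the pencil in (T). For general $\bar p_2$, let $\omega\in\Phi$ be the member that vanishes at $\bar p_2$. By (T), $\omega$ also vanishes at every $\bar p_3$ near $\bar p_1$ occurring in the fibre through $(\bar p_1,\bar p_2)$. The corresponding vectors $\ell(\bar p_3)$ fill a smooth germ in $Z$ with tangent space $T_1\cap T_2$.

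Let $\varphi$ be the first nonzero Taylor term of $\omega|_Z$ at $\ell(\bar p_1)$. It is a form of degree $e\ge2$ on $T_1$. It vanishes on the subspace $T_1\cap T_2$, which has codimension $s$ in $T_1$.

**Claim.** *There is a subspace $E\subset T_1^\vee$ of dimension at most $s+1$, depending only on $\bar p_1$ and $\omega$, whose restriction to $T_1\cap T_2$ is not injective.*

Let $E_0\subset T_1^\vee$ be the smallest subspace with $\varphi\in\operatorname{Sym}^eE_0$.

If $e=2$, the image of $T_1\cap T_2$ in $E_0^\vee$ is isotropic and has codimension at most $s$. Thus $\dim E_0\le2s$, and any $E\subset E_0$ of dimension $\lfloor\frac12\dim E_0\rfloor+1$ works.

If $e\ge3$, take $E=E_0$. Its restriction is not injective, since $\varphi\neq0$ vanishes on $T_1\cap T_2$. To bound its dimension, we use the classical prolongation property [GH]. Near a general point of $Z$, the linear forms vanishing to order at least $e$ form a vector bundle. Extend $\omega$ to a local section and differentiate in a direction $\xi\in T_1$. The result is a linear form vanishing to order at least $e-1\ge2$, whose term of degree $e-1$ is $-\partial_\xi\varphi$. This form lies in $N_1$. So the first partials of $\varphi$ span a space of dimension at most $s$. That dimension equals $\dim E_0$, which proves the claim.

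Let $U\supset N_1$ be the space of linear forms whose restrictions to $T_1$ lie in $E$. Then $b=\dim U\le2s+1$. The annihilator of $T_1\cap T_2$ is $N_1+N_2$, so the claim gives $U\cap N_2\ne0$.

Let $\psi$ be the wedge product of the differentials of a basis of $U$. It is a $b$-form of degree $b$ on $Y_{\rm reg}$, and it vanishes at $\bar p_2$. The space $U$ depends on $\bar p_2$ only through $\omega$. Hence, for general $\omega\in\Phi$, the form $\psi$ vanishes on every moving component of $\{\omega=0\}\subset Y$. These components are reduced, by Bertini's theorem.

Along a fixed component of multiplicity $k$, the form $d\omega_1\wedge d\omega_2$ vanishes to order at least $2k-1\ge k$. So does $\psi$, since $\Phi\subset U$.

Thus $\psi/\omega$ is regular on $Y_{\rm reg}$, which contains $W_{\rm reg}$. Its restriction to $W_{\rm reg}$ is nonzero by (I). It is a $b$-form of degree $b-1$ with $b<r/a$, contradicting Lemma 2.2(2). ∎

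## 6. Proof of the Theorem

Let $\mathcal P$ be the extension from Proposition 4.1. We first show that $\eta=0$. Suppose instead that $\eta>0$.

In every case of the Theorem except $(d,n)=(6,13)$, we have $r\ge2a$. Then $a\kappa\le m/2$, and Proposition 4.3 gives
$$\beta\le\frac{an}{dn+1}\,\eta<\Big(1-\frac1d\Big)\eta .$$
For $d\le6$, this contradicts Proposition 3.1(1). For $n\ge2d(d-1)$, it contradicts Propositions 5.1 and 3.1(2).

For $(d,n)=(6,13)$, we have $m=15$ and $a\kappa=70/9$. Proposition 4.3 gives
$$\tfrac{79}5\beta\le13\eta+\tfrac5{18}(\rho_1-\rho_2),$$
whereas Proposition 3.1(1) gives
$$\tfrac{79}5\beta\ge\tfrac{9401}{720}\eta+\tfrac{79}{240}(\rho_1-\rho_2).$$
Both coefficients in the lower bound are strictly larger, which is again a contradiction.

So $\eta=0$. Then $\mathcal P=O[\ell]$, $\beta=0$ and $mS=\lambda$. By (4.3), $mt\ge d\lambda$.

The discriminant of $f$ in the coordinates $x$ is a unit. The discriminant of $F\in O[\ell]$ therefore has order $a^{m-1}(d\lambda-mt)\le0$. Being integral, it is also a unit. Thus $X_0=\{\bar F=0\}$ is a smooth hypersurface.

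Smooth hypersurfaces of degree at least three are GIT stable, so their moduli space is separated [MFK]. The families defined by $f$ and $F$ have projectively equivalent generic fibres. Hence $X\cong X_0$, and $X$ is K-polystable. Its automorphism group is finite [MM], so it is K-stable. By [CDS], it admits a Kähler–Einstein metric. ∎
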